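# Compact group actions on classifiable C\*-algebras: classification by equivariant KK-theory and traces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every second countable compact group $G$ we construct an action $\mathcal Z_G$ of $G$ on the Jiang–Su algebra. We classify, up to conjugacy, the $\mathcal Z_G$-absorbing actions on unital classifiable C\*-algebras by equivariant KK-theory and traces. The trace simplex is arbitrary, and no equivariant universal coefficient theorem is assumed. Every action on such an algebra with the restricted tracial Rokhlin property with comparison of Mohammadkarimi and Phillips absorbs $\mathcal Z_G$, so all these actions are classified.

## 1. Introduction

Throughout, $G$ is a second countable compact group, and $\cong_G$ denotes conjugacy (equivariant isomorphism). Call a C\*-algebra *admissible* if it is unital, separable, simple, nuclear and $\mathcal Z$-stable, and *classifiable* if it also satisfies the ordinary UCT. An admissible algebra is either a Kirchberg algebra or is stably finite with nonempty tracial state space $T(A)$.

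Following [MP1, MP2], an action on $A$ has the *restricted tracial Rokhlin property with comparison* if the following holds. Given nonzero $x\in A_+$ and $y\in A^G_+$, there are a projection $p\in A^G$ and a unital completely positive (ucp) map $C(G)\to pAp$ such that
$$1-p\precsim_A x,\qquad 1-p\precsim_{A^G}y,\qquad 1-p\precsim_{A^G}p,$$
and the map is multiplicative, central and equivariant up to any prescribed $\varepsilon$ on prescribed finite sets. The word "restricted" is dropped if, when $\|x\|=1$, one can also arrange $\|pxp\|>1-\varepsilon$.

Mohammadkarimi and Phillips proved permanence results for these actions, and constructed examples far from the Rokhlin property, which they distinguished by equivariant K-theory. We find a complete invariant, for a much larger class of actions.

**Definition 1.1.** Let $A,B$ be unital separable $G$-algebras. An *isomorphism of invariants* consists of

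- an invertible $\kappa\in KK^G(A,B)$ which is *unital*, meaning that it sends $[1_A]$ to $[1_B]$ in $K_0^G(B)$;
- a $G$-equivariant affine homeomorphism $\lambda:T(B)\to T(A)$ with $\tau(\kappa_*x)=\lambda(\tau)(x)$ for all $x\in K_0(A)$ and $\tau\in T(B)$.

**Theorem A.** There is an action of $G$ on $\mathcal Z$, denoted $\mathcal Z_G$, for which $\mathbb C\to\mathcal Z_G$ is a $KK^G$-equivalence and the following holds. For arbitrary actions of $G$ on classifiable algebras $A$ and $B$,
$$A\otimes\mathcal Z_G\cong_G B\otimes\mathcal Z_G\iff\text{the invariants of $A$ and $B$ are isomorphic.}$$

To describe the actions that absorb $\mathcal Z_G$, put $\|a\|_2=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$, and let $A^\infty$ be $\ell^\infty(A)$ modulo the $\|\cdot\|_2$-null sequences. An action is *minimal* if it is faithful and its fixed point algebra has trivial relative commutant.

**Definition 1.2.** An action on a stably finite admissible algebra $A$ is *regular* if:

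- **(R1)** there is a unital equivariant homomorphism $C(G)\to A^\infty\cap A'$;
- **(R2)** $A^G$ is simple and $\mathcal Z$-stable;
- **(R3)** every tracial state of $A^G$ extends to a tracial state of $A$.

**Theorem B.** Let $G$ act on an admissible algebra $A$.

1. If $A$ is stably finite, then $A\cong_G A\otimes\mathcal Z_G$ if and only if the action is regular. If $A$ has a unique trace $\tau$, then (R1) is equivalent to minimality of the action on $\pi_\tau(A)''$.
2. The restricted tracial Rokhlin property with comparison implies $A\cong_G A\otimes\mathcal Z_G$.
3. If $A$ is a Kirchberg algebra, the following are equivalent: $\mathcal Z_G$-absorption, isometric shift-absorption in the sense of [GS], the tracial Rokhlin property with comparison, and its restricted version.

**Corollary C.** Two actions of $G$ on classifiable algebras, each of which is regular or has the restricted tracial Rokhlin property with comparison, are conjugate if and only if their invariants are isomorphic.

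Theorem 6.3 gives a version without the UCT. Theorem B(3) shows that every $G$ acts on every unital Kirchberg algebra with the tracial Rokhlin property with comparison. This solves Problem 8.7 of [MP2], and hence Problem 8.8.

### Previous results

Minimal actions of $G$ on the hyperfinite II₁ factor $\mathcal R$ are unique [MT]. On Kirchberg algebras, Gabe and Szabó [GS] classified isometrically shift-absorbing actions, and Izumi [I2] and Mukohara [Mu] characterized these for compact groups. Once $\mathcal Z_G$ is constructed, the purely infinite case of Theorem A follows from their work.

The new content is the stably finite case. There, the earlier classification results for infinite compact groups known to me concern Rokhlin actions ([Gar, AK], following [I1]), special inductive limit actions [HaR], or duals of classified actions of discrete abelian groups. The recent preprint [X] gives a classification theorem for amenable, strongly outer actions. I have seen only excerpts of it, so I claim no priority when $G$ is finite. I know of no earlier stably finite result comparable to Corollary C for general compact groups, or for $SU(2)$.

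### Method

We use the trace-kernel strategy of Schafhauser and of [CGSTW], together with Szabó's KK-uniqueness theorem [Sz]. Proposition 6.2 adapts Schafhauser's rigidity argument [Sch]. There are three new ingredients.

- Section 4 proves an equivariant absorption theorem, modelled on [EK].
- Proposition 6.1 produces equivariant homomorphisms from nonequivariant ones by Frobenius reciprocity. It removes the need for an equivariant UCT or an equivariant algebraic $K_1$-invariant.
- Section 7 constructs $\mathcal Z_G$ from a stably finite variant of Kumjian's Toeplitz–Pimsner algebras [Ku].

## 2. Preliminaries

A *morphism* is a unital equivariant \*-homomorphism. We write $\varphi\sim\psi$ for unitary equivalence and $\varphi\approx\psi$ for approximate unitary equivalence, always by invariant unitaries. Hilbert modules are countably generated and carry $G$-actions. Representations on them are equivariant but need not be unital. The algebra $C(G,B)=C(G)\otimes B$ has the diagonal action.

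Kasparov products are written as compositions. For nonseparable $E$, the group $KK^G(A,E)$ is the direct limit over separable invariant subalgebras of $E$.

### Quoted results

**(F1)** An isomorphism of K-theory, unit, traces and pairing between classifiable algebras is induced by an isomorphism of the algebras (the classification theorem; see [CGSTW]).

**(F2)** A stably finite admissible algebra $B$ has strict comparison and stable rank one [R]. Hence $\ell^\infty(B)/c_0(B)$ has stable rank one.

**(F3)** Let $B$ be stably finite and admissible, and let $D$ be separable, unital and nuclear. Every continuous affine map $T(B^\infty)\to T(D)$ is induced by a unital homomorphism $D\to B^\infty$, unique up to unitary equivalence. The limit traces have dense convex hull in $T(B^\infty)$. Every unitary in $B^\infty$, or in $B^\infty\cap B'$, is an exponential there [CETW]. Elements of $B^\infty\cap B'$ lift to norm-central sequences ([KR]; see [Sch, §1]).

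**(F4)** Suppose $G$ acts minimally on a unital separable $A$, with $A^G$ simple. Then $A\rtimes G$ is simple [Mu], and $A$ has an invariant pure state ([I2, Theorem 1.1] with [BEK]). If $A^G$ is a Kirchberg algebra, the action is isometrically shift-absorbing [I2, Theorem 1.2]. Isometrically shift-absorbing actions on unital Kirchberg algebras are conjugate whenever there is a unital $KK^G$-equivalence between them [GS, §6].

**(F5)** Any two minimal actions of $G$ on $\mathcal R$ are conjugate [MT].

**(F6)** For admissible $A$, the restricted tracial Rokhlin property with comparison implies (R2) [MP1].

**(F7)** We use these standard facts about compact groups ([Ka]; [MN, §§2–3]). Here $A$ and $I$ are separable.

- (a) An extension with separable nuclear quotient is equivariantly semisplit, by Choi–Effros and averaging. It therefore gives a six-term sequence in $KK^G(A,-)$.
- (b) Every class in $KK^G(A,I)$ is represented by a *Cuntz pair*: two representations on one Hilbert $I$-module with compact difference.
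- (c) Suppose an extension of $A$ by $I$, with equivariant completely positive section $\chi$, has zero class in $KK^G_1(A,I)$. Then for some representation $\pi$, the map $\chi\oplus\pi$ is a compact perturbation of a representation.
- (d) (Frobenius reciprocity.) Forgetting the action and evaluating at $1\in G$ gives an isomorphism $KK^G(A,C(G,B))\cong KK(A,B)$.

**(F8)** [Sz, Theorem C]. Let $A,I$ be separable, with $I\cong_G I\otimes\mathcal K$ for the trivial action on $\mathcal K$. Call a representation $\varphi$ on $I^2$ *absorbing* if, for every representation $(\pi,\mathcal F)$, there is a norm-continuous path of invariant unitaries $U_t:I^2\oplus\mathcal F\to I^2$, $t\ge0$, such that for all $a\in A$,
$$U_t(\varphi\oplus\pi)(a)U_t^*-\varphi(a)\ \text{ is compact and tends to }0.\tag{1}$$
Suppose two absorbing representations $\varphi,\psi$ form a Cuntz pair of class zero. Then there are unitaries $v_t\in1+M_2(I)$ with $v_t\varphi(a)v_t^*\to\psi(a)$ for all $a$, and $\max_g\|g\cdot v_t-v_t\|\to0$.

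(The cocycle representations in [Sz] are representations on modules with a perturbed $G$-action, so (1) implies absorption as defined there.)

### Sequence algebras

For a unital $G$-algebra $B$, let $\ell_G(B)\subset\ell^\infty(B)$ consist of the elements with norm-continuous orbit. Put $E_B=\ell_G(B)/c_0(B)$, and let $\iota:B\to E_B$ be the constant embedding. If $T(B)\ne\emptyset$, let $N_B$ be the image of $\ell_G(B)$ in $B^\infty$. We obtain an extension
$$0\to J_B\to E_B\xrightarrow{q}N_B\to0.$$
By averaging, invariant elements lift to sequences in $B^G$. Thus $E_B^G=\ell^\infty(B^G)/c_0(B^G)$, and (R3) gives $N_B^G=(B^G)^\infty$.

A morphism from a separable nuclear algebra into $E_B$ or $N_B$ is represented by a sequence of equivariant ucp maps into $B$. A function $r:\mathbb N\to\mathbb N$ tending to infinity induces *reparametrizations* $r^*:(x_n)\mapsto(x_{r(n)})$ of $E_B$ and $N_B$.

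**Lemma 2.1.** Let $D$ be separable and nuclear, and let $\varphi,\psi:D\to E_B$ be morphisms.

- (a) If $\varphi\approx\psi$, then $\varphi\sim\psi$.
- (b) (Cf. [Ga].) If $r^*\varphi\sim\varphi$ for every $r$, then $\varphi\sim\iota\varphi'$ for a morphism $\varphi':D\to B$.
- (c) Every element of $B^\infty$ with norm-continuous orbit lies in $N_B$.

*Proof.* Fix a dense sequence $(a_k)$ in the unit ball of $D$. On equivariant ucp maps $D\to B$, consider the complete pseudometric
$$d(\eta,\eta')=\inf_{u\in U(B^G)}\sum_k2^{-k}\|u\eta(a_k)u^*-\eta'(a_k)\|.$$
Both relations in (a) are equivalent to $d(\varphi_n,\psi_n)\to0$ for representing sequences. The hypothesis of (b) says that $(\varphi_n)$ is $d$-Cauchy. Any limit $\varphi'$ is multiplicative and satisfies $\varphi\sim\iota\varphi'$.

For (c), suppose $\|g\cdot x-x\|\le\varepsilon$ on the support of a continuous probability density $f$ on $G$. The sequence $y_n=\int f(g)\,g\cdot x_n\,dg$ lies in $\ell_G(B)$. Let $\delta$ be the $\|\cdot\|_2$-distance to the closed $\varepsilon$-ball of $B$. This function is convex, and $\delta(g\cdot x_n-x_n)\to0$ on the support of $f$. Jensen's inequality and dominated convergence give $\delta(y_n-x_n)\to0$, so $\|y-x\|\le\varepsilon$ in $B^\infty$. ∎

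In particular, the map in (R1) takes values in $N_A$.

**Lemma 2.2.** Let $A$ be a simple unital $G$-algebra and $N$ an equivariant quotient of $\ell_G(A)$. If there is a nonzero equivariant homomorphism $\rho:C(G)\to N\cap A'$, then the action on $A$ is minimal.

*Proof.* Since $C(G)$ has no nontrivial invariant ideals, $\rho$ is injective, so the action is faithful. Since $A$ is simple, the equivariant homomorphism
$$\Phi:C(G,A)\to N,\qquad f\otimes a\mapsto\rho(f)a\tag{2}$$
is injective too. For $a\in A$, the function $\hat a(g)=g\cdot a$ is invariant, so $\Phi(\hat a)$ is represented by a sequence in $A^G$. Thus any $z\in A\cap(A^G)'$ commutes with $\Phi(\hat a)$, hence with $\hat a(1)=a$. So $z$ is a scalar. ∎

Therefore (F4) applies to every regular $G$-algebra $A$. For each nonzero finite-dimensional representation $V$ of $G$,
$$(A\otimes\mathbb B(V))^G\ \text{ is simple},\tag{3}$$
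because it is a corner of a matrix algebra over $A\rtimes G\cong(A\otimes\mathcal K(L^2G))^G$.

## 3. Morphisms into the tracial sequence algebra

In this section $B$ is regular.

**Lemma 3.1.** Let $S\subset\ell^\infty(C(G,B))$ be a separable unital C\*-subalgebra. There are equivariant ucp maps $\Phi_n:C(G,B)\to B$ such that $\Psi(f)=(\Phi_n(f_n))_n$ defines a homomorphism $S\to B^\infty$ with the following properties.

- (i) $\Psi(f)=(b_n)_n$ if each $f_n$ is the constant function $b_n$.
- (ii) $\limsup_n\sup_\tau|\tau(\Phi_n(f_n))|\le\limsup_n\sup_{g,\tau}|\tau(f_n(g))|$.
- (iii) $\Psi(f)=0$ if $\max_g\|f_n(g)\|_2\to0$.

*Proof.* Represent the morphism $C(G,B)\to N_B$ from (2) by equivariant ucp maps $\Phi'_k$. In $\|\cdot\|_2$, they are asymptotically multiplicative and asymptotically fix constant functions. Every trace on $C(G,B)$ is in the closed convex hull of the traces $\tau\circ\mathrm{ev}_g$. So, for each fixed $f\in C(G,B)$,
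$$\limsup_k\sup_\tau|\tau(\Phi'_k(f))|\le\sup_{g,\tau}|\tau(f(g))|.$$
Take $\Phi_n=\Phi'_{k(n)}$, with $k(n)$ increasing fast enough to give multiplicativity, (i) and (ii) on countable dense sets. Applying (ii) to $f^*f$ gives (iii). ∎

A homomorphism $\theta=(\theta_n):D\to B^\infty$ *has trace map* $\lambda:T(B)\to T(D)$ if $\sup_\tau|\tau(\theta_n(d))-\lambda(\tau)(d)|\to0$ for every $d\in D$.

**Proposition 3.2.** Let $D$ be a separable unital nuclear $G$-algebra, and let $\lambda:T(B)\to T(D)$ be continuous, affine and equivariant.

- (a) There is a morphism $D\to N_B$ with trace map $\lambda$.
- (b) For any two such morphisms $\theta,\theta'$, there is a unitary $u\in E_B^G$ with $\theta'=\operatorname{Ad}q(u)\circ\theta$.
- (c) If moreover $\theta j=\theta'j=q\iota$ for some morphism $j:B\to D$, then $u$ can be chosen to commute with $\iota(B)$.

*Proof.* (a) Apply (F3) to the composition $T(B^\infty)\to T(B)\to T(D)$. We get a homomorphism with trace map $\lambda$, represented by ucp maps $\eta_n$ which need not be equivariant. Put
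$$\hat\eta_n(d)(g)=g\cdot\eta_n(g^{-1}\cdot d).$$
These are equivariant ucp maps $D\to C(G,B)$. Orbits are compact, so the $\hat\eta_n$ are asymptotically multiplicative in $\max_g\|\cdot\|_2$. Since $\lambda$ is equivariant, we also have $\tau(\hat\eta_n(d)(g))\to\lambda(\tau)(d)$ uniformly in $g$ and $\tau$.

Apply Lemma 3.1 with $S$ containing $B$ and all $(\hat\eta_n(d))_n$. By (iii), $(\Phi_n\hat\eta_n)_n$ defines a morphism. Given $d$, choose $b\in B$ with $\tau(b)=\lambda(\tau)(d)$ for all $\tau$ (Cuntz–Pedersen; see [CETW, §1]). Applying (ii) to $(\hat\eta_n(d)-b)_n$ shows that the trace map is $\lambda$.

(b) By (F3), $\theta'=\operatorname{Ad}(e^{ik})\theta$ for some self-adjoint $k=(k_n)\in B^\infty$. The functions $\hat k_n(g)=g\cdot k_n$ are invariant. Since the representing maps $\theta_n,\theta'_n$ are equivariant and orbits are compact,
$$\max_g\|e^{i\hat k_n(g)}\theta_n(d)-\theta'_n(d)e^{i\hat k_n(g)}\|_2\to0 .$$
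Apply Lemma 3.1 to an algebra containing $B$ and the sequences involved. Then $h_n=\Phi_n(\hat k_n)$ is invariant and self-adjoint, and $u=(e^{ih_n})_n$ works.

(c) Now the unitary given by (F3) commutes with $B$, so we can take $k\in B^\infty\cap B'$. The same argument shows that $(h_n)\in B^\infty\cap B'$. By (F3), there is a self-adjoint norm-central sequence $(h'_n)$ with $\|h'_n-h_n\|_2\to0$. Averaging each $h'_n$ over $G$ preserves both properties. Take $u$ to be the exponential of the averaged sequence. ∎

## 4. Equivariant absorption

In Sections 4 and 5, $A$ and $B$ are regular, and we write $E,J,N$ for $E_B,J_B,N_B$. Fix a morphism $\theta:A\to N$ and an equivariant ucp lift $\chi:A\to E$.

**Lemma 4.1.** Let $e\in A^G_+$ have norm one, let $h\in J^G$ be a positive contraction, let $X\subset J$ be finite, and let $\varepsilon>0$. There is a contraction $s\in J^G$ with
$$\|s^*s-h\|<\varepsilon,\qquad\|\chi(e)s-s\|<\varepsilon,\qquad\|xs\|<\varepsilon\quad(x\in X).$$

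*Proof.* Let $\delta>0$. Choose a positive contraction $u\in J^G$ with $\|x-xu\|<\delta$ for $x\in X$, and put $m=1-\chi(e)+u$. Represent $m$ by positive elements $m_n\in B^G$, and $h$ by positive contractions $h_n\in B^G$. Let $f:[0,\infty)\to[0,1]$ be continuous and supported in $[0,\delta^2]$, with $f(0)=1$.

We have $q(f(m))=\theta(f(1-e))$. The element $f(1-e)$ is nonzero, hence full in $A^G$. Using (R3), we obtain
$$\liminf_n\min_{\sigma\in T(B^G)}\sigma(f(m_n))>0,\qquad\max_{\sigma\in T(B^G)}\sigma(h_n)\to0.$$
Strict comparison in $B^G$ gives $(h_n-\delta)_+\precsim f(m_n)$ for large $n$. Hence there are $s_n\in\overline{f(m_n)B^G}$ with $s_n^*s_n=(h_n-2\delta)_+$.

Then $s=(s_n)$ lies in $J^G$ and $s^*ms\le\delta^2$. It follows that $\|(1-\chi(e))s\|\le\delta$ and $\|us\|\le\delta$. Take $\delta$ small. ∎

Call a separable invariant subalgebra $E_0\subset E$ *good* if it contains $\iota(B)$ and $\chi(A)$, and Lemma 4.1 holds with $I=E_0\cap J$ in place of $J$. Every separable subset of $E$ lies in a good subalgebra: repeatedly adjoin solutions $s$ for countable dense sets of data, and close the union.

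Fix a good $E_0$, acting on $I$ by multiplication.

**Lemma 4.2.** As equivariant Hilbert modules, $I\cong\ell^2\otimes I\cong\ell^2\otimes L^2(G)\otimes I$. Every Hilbert $I$-module is an equivariant direct summand of $I$.

*Proof.* Lemma 4.1 with $X=\{h\}$ verifies the Hjelmborg–Rørdam criterion [HjR], so $I^G$ is stable. Since $I^G$ contains an approximate unit of $I$, we get $I\cong\ell^2\otimes I$.

Let $V$ be a finite-dimensional representation. By (3), the projection onto $\mathbb C$ is full in $(B\otimes\mathbb B(V\oplus\mathbb C))^G$. So there is an invariant isometry $V\otimes B\to B^n$ for some $n$. It is a matrix over $B$, and so it makes $V\otimes I$ a summand of $I^n$.

By Peter–Weyl, $\ell^2\otimes L^2(G)\otimes I$ is a summand of $\ell^2\otimes I$. Kasparov's equivariant stabilization theorem now gives the remaining assertions. ∎

**Lemma 4.3.** Let $\eta:A\to I$ be equivariant and completely positive (cp). For finite $F\subset A$, finite $X\subset I$ and $\varepsilon>0$, there is $v\in I^G$ with
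$$\|v^*\chi(a)v-\eta(a)\|<\varepsilon\quad(a\in F),\qquad\|xv\|<\varepsilon\quad(x\in X).$$

*Proof.* Let $\mathcal C$ be the set of maps satisfying the conclusion. It is point-norm closed. It is also closed under sums: use $v_1+v_2$, where $v_2$ is chosen after adding $v_1^*\chi(F\cup F^*)$ to $X$. Fix an invariant pure state $\omega$ of $A$, with GNS space $H$ and cyclic vector $\Omega$.

*Step 1. If $\sum_id_i\otimes c_i\in A\odot I$ is invariant, then $\mathcal C$ contains the map*
$$a\mapsto\sum_{i,j}\omega(d_i^*ad_j)\,c_i^*c_j.\tag{4}$$

Let $L$ be the left kernel of $\omega$. Purity gives $\ker\omega=L+L^*$. Take $e=1-u$, with $u$ far out in an invariant approximate unit of $L\cap L^*$. Then $e\in A^G_+$ has norm one, and $e\,d_i^*ad_j\,e$ is as close as we wish to $\omega(d_i^*ad_j)e^2$ for $a\in F$. Choose a positive contraction $h\in I^G$ with $hc_j$ close to $c_j$ for all $j$.

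Apply Lemma 4.1 inside $I$, with a finite set containing the elements
$$\chi(e)\chi(d_i)^*\chi(a)\chi(d_j)\chi(e)-\chi(e\,d_i^*ad_j\,e),\qquad\chi(e^2)-\chi(e)^2,\qquad x\chi(d_i).$$
For the resulting $s$, the element $s^*\chi(d_i)^*\chi(a)\chi(d_j)s$ is close to $\omega(d_i^*ad_j)h$. So the invariant element $v=\sum_i\chi(d_i)sc_i$ works.

*Step 2. The map $\eta$ is a limit of sums of maps of the form (4).*

By nuclearity, $\eta$ is a point-norm limit of sums of maps
$$a\mapsto\sum_{i,j}f_{ij}(a)\,c_i^*c_j,\tag{5}$$
where $(f_{ij}):A\to M_n$ is cp and $c_i\in I$. Elements whose orbits span finite-dimensional spaces are dense in $I$. After approximating and changing basis, we may therefore assume that $g\cdot c_j=\sum_iw_{ij}(g)c_i$ for a unitary representation $w$ on $\mathbb C^n$.

Since $\eta$ is equivariant, we may average the approximating maps over $G$. The map (5) corresponds to the positive functional $\hat f((a_{ij}))=\sum f_{ij}(a_{ij})$ on $A\otimes M_n$. Averaging (5) amounts to averaging $\hat f$, where $G$ acts on $M_n$ by $\operatorname{Ad}w$. So we may assume that $\hat f$ is invariant.

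By (3), the algebra $(A\otimes\mathbb B(\mathbb C^n\oplus\mathbb C))^G$ acts faithfully on the nonzero space $(H\otimes(\mathbb C^n\oplus\mathbb C))^G$. Hence its corner $(A\otimes M_n)^G$ acts faithfully on $(H\otimes\mathbb C^n)^G$. Invariant functionals factor through the expectation onto $(A\otimes M_n)^G$, so $\hat f$ is a weak\* limit of sums of vector functionals of invariant vectors.

By averaging, each invariant vector is a limit of vectors $\sum d_i\Omega\otimes e_i$ with $\sum d_i\otimes e_i\in A\otimes\mathbb C^n$ invariant. For such a vector, $\sum d_i\otimes c_i$ is invariant and (5) becomes (4). ∎

**Proposition 4.4.** Let $\varphi:A\to\mathbb B(I^2)$ be an equivariant \*-linear map which agrees with $\chi\oplus0$ modulo compacts. Then for every representation $(\pi,\mathcal F)$ there is a path $U_t$ as in (1).

*Proof.* Let $\Pi=1\otimes\pi$ on $\mathcal F'=\ell^2\otimes\mathcal F$. Fix a norm-continuous path of isometries $S_t$ on $\ell^2$ with $S_t^*\to0$ strongly, obtained by rotating between isometries with orthogonal ranges. On $\mathcal F'$ they commute with $\Pi$, and $\|kS_t\|\to0$ for every compact operator $k$ defined on $\mathcal F'$.

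We claim that there is an invariant adjointable isometry $V:\mathcal F'\to I^2$ such that $\delta(a)=\varphi(a)V-V\Pi(a)$ is compact for all $a$. By Lemma 4.2, the summand on which $\Pi$ vanishes embeds in the second copy of $I$. So we may assume $\Pi$ is unital, and work with $\chi$ on the first copy. Lemma 4.2 also lets us regard $\mathcal F'$ as a summand of $I$, and $\Pi$ as a map into $M(I)$.

Let $a_1=1,a_2,\dots$ be dense among the self-adjoint contractions of $A$. Choose an invariant quasicentral approximate unit $(e_n)$ of $I$, with $e_0=0$ and $e_{n+1}e_n=e_n$, such that $f_n=(e_n-e_{n-1})^{1/2}$ satisfies $\sum_n\|[f_n,\Pi(a_k)]\|<\infty$ for each $k$. By Lemma 4.3, choose $v_n\in I^G$ inductively so that, for $k\le n$ and $m<n$, the elements
$$v_n^*\chi(a_k)v_n-e_{n+1}\Pi(a_k)e_{n+1},\qquad v_m^*\chi(a_k)v_n,\qquad e_nv_n$$
have norm less than $2^{-n}$.

The estimates for $a_1$ bound the partial sums of $V_0=\sum v_nf_n$. The series converges strictly, by the last estimate and because $f_ne_k=0$ for $n\ge k+2$. Modulo $I$,
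$$V_0^*\chi(a)V_0\equiv\sum_nf_n\Pi(a)f_n\equiv\Pi(a).$$
Since $\chi$ is multiplicative modulo $I$, it follows that $\chi(a)V_0-V_0\Pi(a)\in I$. On $\mathcal F'$, the operator $V_0^*V_0-1$ is compact, so $|V_0S_t|$ is invertible for large $t$. The polar part of $V_0S_t$ proves the claim.

Put $V_t=VS_t$, and let $W:\mathcal F'\oplus\mathcal F\to\mathcal F'$ be the shift unitary. Define invariant unitaries
$$U_t(\xi,\zeta)=(1-V_tV_t^*)\xi+V_tW(V_t^*\xi,\zeta).$$
Then $U_t(\varphi\oplus\pi)(a)-\varphi(a)U_t$ is a fixed finite sum of terms, each a product of contractions with $\delta(a)S_t$ or $(\delta(a^*)S_t)^*$. This proves (1). ∎

## 5. Classification of lifts

Let $P_\theta=\{(a,x)\in A\oplus E:\theta(a)=q(x)\}$, with coordinate maps $p_A$ and $p_E$. It is an extension of $A$ by $J$.

A *lift* of $\theta$ is a morphism $\varphi:A\to E$ with $q\varphi=\theta$. It gives a splitting $\tilde\varphi=(\mathrm{id},\varphi):A\to P_\theta$. Two lifts form a Cuntz pair, with class $\langle\varphi,\psi\rangle\in KK^G(A,J)$. By split exactness, this is the unique class mapping to $[\tilde\varphi]-[\tilde\psi]$.

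**Theorem 5.1.**

- (a) Suppose $x\in KK^G(A,P_\theta)$ satisfies $p_A\circ x=1_A$, and $p_E\circ x$ is unital. Then $x=[\tilde\varphi]$ for some lift $\varphi$.
- (b) If two lifts satisfy $[\tilde\varphi]=[\tilde\psi]$, then $\varphi\sim\psi$.

*Proof.* (a) Choose a good $E_0$ such that $x$ comes from $P_0=P_\theta\cap(A\oplus E_0)$. The map $E_0\to M(I)\oplus E_0/I$ is injective. Hence every representation on $I^2$ which is a compact perturbation of $\chi\oplus0$ defines an equivariant homomorphism $A\to M_2(E_0)$ lifting $\theta\oplus0$.

Since $1_A$ lifts to $x$, the extension $0\to I\to P_0\to A\to0$ has class zero. By (F7c) and Proposition 4.4, $\chi\oplus0$ is a compact perturbation of a representation $\psi$. The difference $x-[\tilde\psi]$ comes from some $z\in KK^G(A,I)$, which we represent by a Cuntz pair $(\pi_+,\pi_-)$.

Let $U_t$ be the path given by Proposition 4.4 for $\psi$ and $\pi_-$, and put $\psi_\pm=U_0(\psi\oplus\pi_\pm)U_0^*$. The pair $(\psi_+,\psi_-)$ has class $z$. By (1), the pair $(\psi_-,\psi)$ is homotopic to $(\psi,\psi)$. Therefore $\psi_+:A\to M_2(E_0)$ lifts $\theta\oplus0$, and $[\tilde\psi_+]=x$.

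It remains to correct the unit. Because $B\rtimes G$ is simple, $E^G$ is a full corner of $E\rtimes G$, so $K_0^G(E)=K_0(E^G)$. The hypothesis thus gives $[\psi_+(1)]=[1]$ in $K_0(E^G)$. By (F2) applied to $B^G$, there is a unitary $v\in M_2(E^G)$ with $v\psi_+(1)v^*=1\oplus0$.

The unitary $q(v)$ is diagonal. By (F3) applied to $B^G$, it lifts to a diagonal unitary $w\in M_2(E^G)$. Then $w^*v\in1+M_2(J^G)$, and $\operatorname{Ad}(w^*v)\psi_+=\varphi\oplus0$ for a lift $\varphi$ with $[\tilde\varphi]=x$.

(b) Take $\chi=\varphi$. Choose a good $E_0\supset\psi(A)$ so large that the Cuntz pair has class zero in $KK^G(A,I)$. By Proposition 4.4, both $\varphi\oplus0$ and $\psi\oplus0$ are absorbing. The unitaries $v_t$ from (F8) asymptotically commute with $1\oplus0$. Averaging their upper left entries over $G$ and taking polar parts gives $\varphi\approx\psi$. Apply Lemma 2.1(a). ∎

## 6. Classification of regular actions

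In this section $A$ and $B$ are regular. Let $\mathcal Q$ be the universal UHF algebra, and let $i_B:B\to B\otimes\mathcal Q$ be the first factor embedding. We call $\tau\mapsto\tau\circ\varphi$ the trace map of a unital homomorphism $\varphi:A\to B$.

**Proposition 6.1 (existence).** Let $\kappa\in KK^G(A,B)$ be unital. Let $\varphi_0:A\to B$ be a unital homomorphism, not necessarily equivariant, whose trace map $\lambda$ is equivariant. Suppose that
$$i_B\circ\kappa=[i_B\varphi_0]\quad\text{in }KK(A,B\otimes\mathcal Q).\tag{6}$$
Then there is a morphism $\varphi:A\to B$ with trace map $\lambda$ such that $[\iota\varphi]=\iota\circ\kappa$ in $KK^G(A,E_B)$.

*Proof.* We construct a morphism into $E_B$ that is equivalent to all its reparametrizations. To achieve this, we make the only KK-theoretic choice before passing to sequence algebras.

Let $C=C(G,B\otimes\mathcal Q)$, and let $j:B\to C$ be the embedding as constant functions. Define a morphism $\Theta:A\to C$ by
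$$\Theta(a)(g)=g\cdot\varphi_0(g^{-1}\cdot a)\otimes1.$$
By (6) and Frobenius reciprocity, $[\Theta]=j\circ\kappa$ in $KK^G(A,C)$. Consider
$$M=\{(a,f,b)\in A\oplus C([0,1],C)\oplus B:\ f(0)=\Theta(a),\ f(1)=j(b)\}.$$
This is an extension of $A\oplus B$ by the suspension of $C$. Its boundary map sends $(1_A,\kappa)$ to $\pm([\Theta]-j\circ\kappa)=0$. Fix, once and for all, a class $y\in KK^G(A,M)$ lifting $(1_A,\kappa)$.

For any morphism $\mu:C\to N_B$ with $\mu j=q\iota$, put
$$M_\mu=\{(a,f,x)\in A\oplus C([0,1],C)\oplus E_B:\ f(0)=\Theta(a),\ \mu(f(1))=q(x)\}.$$
There are morphisms
$$M\longrightarrow M_\mu\longleftarrow P_{\mu\Theta},\tag{7}$$
given by $(a,f,b)\mapsto(a,f,\iota(b))$ and $(a,x)\mapsto(a,\Theta(a),x)$.

The second arrow is the identity on the common ideal $J_B$. On the quotients, it is the inclusion of $A$ into the mapping cylinder of $\Theta$, which is an equivariant homotopy equivalence of nuclear algebras. By (F7a) and the five lemma, this arrow induces an isomorphism on $KK^G(A,-)$. So $y$ determines a class $x_\mu\in KK^G(A,P_{\mu\Theta})$, with
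$$p_A\circ x_\mu=1_A,\qquad p_E\circ x_\mu=\iota\circ\kappa.$$

By Proposition 3.2(a), choose $\mu$ with trace map $\tau\mapsto\mathrm{Haar}\otimes\tau\otimes\tau_{\mathcal Q}$. By Proposition 3.2(b), we can conjugate it so that $\mu j=q\iota$. Since $\lambda$ is equivariant, $\mu\Theta$ has trace map $\lambda$. Theorem 5.1(a) gives a lift $\psi$ of $\mu\Theta$ with $[\tilde\psi]=x_\mu$.

Let $r^*$ be a reparametrization, and put $\mu'=r^*\mu$. Then $\mu'$ has the same trace map as $\mu$, and $\mu'j=q\iota$. By Proposition 3.2(c), $\mu'=\operatorname{Ad}q(u)\circ\mu$ for an invariant unitary $u$ commuting with $\iota(B)$.

Both $r^*$ and $\operatorname{Ad}u$ fix $\iota(B)$ pointwise. Applied in the $E_B$-coordinate, each therefore maps the diagram (7) for $\mu$ to the diagram for $\mu'$, with the identity on $M$. So both send $x_\mu$ to $x_{\mu'}$. Hence $r^*\psi$ and $\operatorname{Ad}u\circ\psi$ are lifts of $\mu'\Theta$ with the same class. Theorem 5.1(b) gives $r^*\psi\sim\psi$, and Lemma 2.1(b) finishes the proof. ∎

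**Proposition 6.2 (rigidity).** Let $\varphi:A\to B$ and $\psi_0:B\to A$ be morphisms with mutually inverse trace maps. Suppose $[\iota_B\varphi]=\iota_B\circ\kappa$ for a unital $KK^G$-equivalence $\kappa$. Then $\varphi\approx\varphi'$ for an equivariant isomorphism $\varphi'$.

*Proof. Step 1. If $\psi_1,\psi_2:B\to E_A$ are morphisms that agree modulo $J_A$, then*
$$\langle\psi_1\varphi,\psi_2\varphi\rangle=\langle\psi_1,\psi_2\rangle\circ\kappa.\tag{8}$$

The equality $[\iota_B\varphi]=\iota_B\circ\kappa$ holds in $KK^G(A,S)$ for some separable invariant $S\subset E_B$ containing $\iota_B(B)$. Represent $\psi_i$ by equivariant ucp maps $\psi_{i,n}$, and define
$$\bar\psi_i((x_k)_k)=(\psi_{i,n}(x_{k(n)}))_n .$$
If $k(n)\to\infty$ slowly enough, these are morphisms $S\to E_A$ that agree modulo $J_A$. They satisfy $\bar\psi_i\iota_B=\psi_i$. Composing the equality in $KK^G(A,S)$ with $\langle\bar\psi_1,\bar\psi_2\rangle$ gives (8).

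*Step 2. There is a morphism $\psi:B\to A$ with $\psi\varphi\approx\mathrm{id}_A$.*

By Proposition 3.2(b), some $\psi_1\sim\iota_A\psi_0$ satisfies $q\psi_1\varphi=q\iota_A$. Put
$$z=\langle\iota_A,\psi_1\varphi\rangle\circ\kappa^{-1}\in KK^G(B,J_A).$$
Its image in $KK^G(B,E_A)$ kills $[1_B]$. So Theorem 5.1(a), applied to $[\tilde\psi_1]+z$, gives a lift $\psi_2$ of $q\psi_1$ with $\langle\psi_2,\psi_1\rangle=z$. By (8), $\langle\psi_2\varphi,\iota_A\rangle=0$. By Theorem 5.1(b), after conjugating $\psi_2$ we have $\psi_2\varphi=\iota_A$.

For any reparametrization we also have $r^*\psi_2\varphi=\iota_A$. Proposition 3.2(c), with $j=\varphi$, gives an invariant unitary $u$ commuting with $\iota_A(A)$ such that $r^*\psi_2$ and $\operatorname{Ad}u\circ\psi_2$ agree modulo $J_A$. By (8),
$$\langle r^*\psi_2,\operatorname{Ad}u\circ\psi_2\rangle\circ\kappa=\langle\iota_A,\iota_A\rangle=0.$$
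Since $\kappa$ is invertible, Theorem 5.1(b) gives $r^*\psi_2\sim\psi_2$. Lemma 2.1(b) produces $\psi$.

*Step 3. Intertwining.* The morphism $\psi$ induces $\psi_E:E_B\to E_A$, and
$$[\iota_A]=[\psi_E\iota_B\varphi]=[\iota_A\psi]\circ\kappa.$$
Thus $(\psi,\varphi,\kappa^{-1})$ satisfies the hypotheses of the proposition. Step 2 gives $\varphi_1$ with $\varphi_1\psi\approx\mathrm{id}_B$. Then $\varphi_1\approx\varphi_1\psi\varphi\approx\varphi$, so $\varphi\psi\approx\mathrm{id}_B$.

Elliott's intertwining argument, run with invariant unitaries, gives an isomorphism $\varphi'=\lim\operatorname{Ad}u_n\circ\varphi$ with $u_n\in B^G$. It is equivariant. ∎

**Theorem 6.3.** Let $A$ and $B$ be regular $G$-algebras.

- (a) $A\cong_GB$ if and only if there are a unital $KK^G$-equivalence $\kappa$ and an isomorphism of C\*-algebras $\varphi_0:A\to B$, with equivariant trace map, satisfying (6).
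- (b) If $A$ and $B$ satisfy the UCT, then $A\cong_GB$ if and only if their invariants are isomorphic.

*Proof.* Necessity is clear in both parts.

(a) Composing (6) with $\varphi_0^{-1}\otimes\mathrm{id}_{\mathcal Q}$ and $\kappa^{-1}$ gives $i_A\circ\kappa^{-1}=[i_A\varphi_0^{-1}]$. Apply Proposition 6.1 in both directions, and then Proposition 6.2.

(b) By (F1), there is an isomorphism $\varphi_0$ inducing $\kappa_*$ and $\lambda$. The groups $K_*(B\otimes\mathcal Q)$ are divisible, so the UCT gives
$$KK(A,B\otimes\mathcal Q)=\operatorname{Hom}(K_*(A),K_*(B\otimes\mathcal Q)).$$
Hence (6) holds. ∎

## 7. The model action

### 7.1 Minimal actions on $\mathcal R$

Choose lists $g_{n,1}=1,g_{n,2},\dots,g_{n,k_n}$ in $G$, with $k_n\ge2$, whose empirical measures $\mu_n$ converge to Haar measure. Let $Y$ be the limit of the algebras $C(G,M_{k_1\cdots k_{n-1}})$ under the maps $f\mapsto\operatorname{diag}_l f(\,\cdot\,g_{n,l})$, with $G$ acting by left translation.

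A nonzero function eventually becomes nowhere zero, so $Y$ is simple. A trace on $Y$ is a sequence of probability measures with $\nu_n=\nu_{m+1}*\mu_m*\cdots*\mu_n$. Letting $m\to\infty$ shows that each $\nu_n$ is Haar measure. So $Y$ has a unique trace, and its weak closure is $\mathcal R$. The centres of the building blocks give a central sequence of morphisms $C(G)\to Y$.

**Lemma 7.1.** Let $A$ be a separable unital simple nuclear infinite-dimensional $G$-algebra with a unique trace $\tau$. Then (R1) holds if and only if the action on $\pi_\tau(A)''\cong\mathcal R$ is minimal.

*Proof.* By Kaplansky's theorem, $A^\infty=\mathcal R^\infty$. Assume (R1). The map (2) extends to $C(G)\otimes\mathcal R$, and the extension is injective because $\mathcal R$ is a simple C\*-algebra. So the proof of Lemma 2.2 applies to $z\in\mathcal R\cap(A^G)'$ and gives minimality.

In particular, the action on the weak closure of $Y$ is minimal. By (F5), every minimal action on $\mathcal R$ is conjugate to it, which proves the converse. ∎

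### 7.2 Construction

Let $D=\mathcal Z^{\otimes\mathbb N}\cong\mathcal Z$, with the trivial action, its trace $\tau$, and the shift $\mathrm{sh}(d)=1\otimes d$. In the first tensor factor, choose a positive contraction $h$ whose distribution is Lebesgue measure on $[0,1]$ [R, Theorem 2.1].

Choose representations $V_n=\mathbb C^{d_n}$ ($n\ge1$) of $G$ by *real* orthogonal matrices $w^{(n)}(g)$, such that every finite-dimensional representation is contained in some $V_n$. Put $c_n=2^{-n}/d_n$, so that
$$\sum_nc_nd_n=1.\tag{9}$$
Let $X_n=\overline{(c_n-h)_+D}$, a right Hilbert $D$-module with left action $d\cdot\xi=\mathrm{sh}(d)\xi$. Put $X=\bigoplus_nV_n\otimes X_n$.

Let $\mathcal T$ be the Toeplitz–Pimsner algebra of $X$. It is generated by $D$ and the creation operators $S_\xi$ on the Fock module $\bigoplus_{m\ge0}X^{\otimes m}$, and it carries the action $g\cdot S_\xi=S_{g\xi}$. Define
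$$\mathcal Z_G=\mathcal Z\otimes\mathcal T^{\otimes\mathbb N},$$
with the trivial action on the first factor.

The algebra $\mathcal T$ is nuclear [BO, §4.6], and $D\to\mathcal T$ is a $KK^G$-equivalence ([P]; the proof is equivariant, as used in [Me]). So the unit map of every finite tensor power of $\mathcal T$ is a $KK^G$-equivalence. Slicing by an invariant state gives equivariant expectations from $\mathcal T^{\otimes\mathbb N}$ onto these powers. The inductive limit is therefore also the homotopy limit [MN, §2.4]. Hence $\mathbb C\to\mathcal Z_G$ is a $KK^G$-equivalence.

Call $(x_1,\dots,x_{d_n})$ in a $G$-algebra a *$V_n$-tuple* if $g\cdot x_j=\sum_iw^{(n)}_{ij}(g)x_i$. Since the matrices are real orthogonal, the adjoint of a tuple is a tuple, and $\sum_ix_iy_i$ is invariant for any two $V_n$-tuples. Every finite-dimensional invariant subspace is spanned by a tuple.

For real $f\in C_0([0,c_n))$, put $s_{n,i}(f)=S_{e_i\otimes f(h)}$. These elements form a $V_n$-tuple. They have orthogonal ranges for distinct $(n,i)$, and
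$$s_{n,i}(f)^*\,d\,s_{n,j}(f)=\delta_{ij}\,f(h)^2\,\mathrm{sh}(d)\qquad(d\in D).\tag{10}$$

**Lemma 7.2.** If $A$ is a simple unital $G$-algebra, then $A\otimes\mathcal T$ and $(A\otimes\mathcal T)^G$ are simple.

*Proof.* Suppose $x\ne0$ is a positive element in a proper ideal of either algebra. Let $P:A\otimes\mathcal T\to A\otimes D$ be the vacuum expectation. The vacuum is cyclic, so $P(z^*xz)\neq0$ for some $z\in A\otimes\mathcal T$. Since $A\otimes D$ is simple, a finite sum of elements of this form is invertible. After approximating and scaling, we get a $V_n$-tuple $(z_i)$ with
$$b=\sum_iP(z_i^*xz_i)\ge1.$$

Choose $f_k\ge0$ of norm one, supported in $(c_n-1/k,c_n)$. Then $\|S_\xi^*s_{n,i}(f_k)\|\to0$ for every $\xi\in X$. The kernel of $P$ is the closed span of words that begin with a creation operator or end with an annihilation operator. So, by (10), the invariant elements $y_k=\sum_iz_is_{n,i}(f_k)$ satisfy
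$$\|y_k^*xy_k-f_k(h)^2(\mathrm{id}\otimes\mathrm{sh})(b)\|\to0.$$

The second term is invariant if $x$ is, and it dominates $f_k(h)^2$. The simple algebra $D$ embeds in the quotient by our ideal, so this term has norm at least one in the quotient. The first term vanishes there, a contradiction. ∎

**Lemma 7.3.** $\mathcal T$ has a unique tracial state.

*Proof. Existence.* We use the traces induced by $\tau$ on adjointable operators [LN, §1]. By (9), the identity of $X$ has trace one, so the induced trace restricts to $\tau$ on $D$. By induction in stages, the identity of each $X^{\otimes m}$ has trace one.

Let $P_N$ be the projection onto the first $N$ Fock levels. It has trace $N$ and commutes with $D$, and $[P_N,S_\xi]$ is supported on one level. Hence every weak\* limit point of the states $N^{-1}\operatorname{Tr}(P_N\,\cdot\,P_N)$ is a trace.

*Uniqueness.* Let $\tau'$ be a trace. It equals $\tau$ on $D$. The trace identity reduces every word to an element of $D$, to a product $S=S_{\xi_1}\cdots S_{\xi_m}$ with $m\ge1$, or to the adjoint of such a product. It suffices to show that $\tau'(S)=0$ when the $\xi_l$ involve only finitely many tensor factors of $D$.

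Let $u_k$ be the copy of $e^{2\pi ih}$ in the $k$-th factor of $D$. For large $k$ we have $u_kS=Su_{k+m}$, so $\tau'(S)=\tau'(Su_{k+m}u_k^*)$. The unitaries $u_{k+m}u_k^*$ are orthonormal for $\tau$. By Bessel's inequality, $\tau'(S)=0$. ∎

Thus $\mathcal Z_G$ is classifiable and has the same Elliott invariant as $\mathcal Z$. By (F1), it is isomorphic to $\mathcal Z$ as a C\*-algebra.

For $t\in\mathcal T$, write $t^{(k)}$ for its copy in the $k$-th factor $\mathcal T$ of $\mathcal Z_G$. This is a central sequence. The next proof is inspired by the theory of the chemical potential [AHKT].

**Lemma 7.4.** Let $A$ be a unital $G$-algebra and $B=A\otimes\mathcal Z_G$. Every tracial state of $B^G$ extends to a tracial state of $B$.

*Proof.* Let $\mathcal S$ be the compact convex set of states $\phi$ of $B$ with $\phi(vy)=\phi(yv)$ for all $v\in B^G$ and $y\in B$. Composing a trace of $B^G$ with averaging over $G$ gives an element of $\mathcal S$. So it suffices to show that every extreme point $\phi$ of $\mathcal S$ is a trace.

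Cutting by a central projection of $\pi_\phi(B)''$ preserves the defining condition of $\mathcal S$, so $\phi$ is factorial. Along a fixed free ultrafilter, put $\psi(t)=\lim_k\phi(t^{(k)})$. Factoriality gives $\lim_k\phi(yt^{(k)})=\phi(y)\psi(t)$ for $y\in B$. Also $\psi|_D=\tau$, because each copy of $D$ lies in $B^G$.

Fix $n$ and $f\neq0$, and write $s_i=s_{n,i}(f)$. Let $(x_i)$ be a $V_n$-tuple in $B$, and let $y\in B$. The element
$$v_k=\sum_ix_i\,s_i^{(k)*}\tag{11}$$
is invariant, so $\phi(v_kys_j^{(k)})=\phi(ys_j^{(k)}v_k)$. In the limit,
$$\phi(x_jy)=\sum_i(\Delta_n)_{ji}\,\phi(yx_i),\qquad\text{where }(\Delta_n)_{ji}=\frac{\psi(s_js_i^*)}{\int f^2}.\tag{12}$$

The matrix $\Delta_n$ is positive. The vectors $(\phi(yx_i))_i$ span $\mathbb C^{d_n}$, as one sees by taking $x_i=s_i^{(1)}$ and $y=s_l^{(1)*}$. So $\Delta_n$ does not depend on $f$. Applying (12) to $(x_i^*)$ and $y^*$ and taking complex conjugates gives $\overline{\Delta_n}\Delta_n=1$. Therefore
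$$\operatorname{Tr}\Delta_n=\tfrac12\operatorname{Tr}(\Delta_n+\Delta_n^{-1})\ge d_n,$$
with equality only if $\Delta_n=1$.

On the other hand, for $0\le f_n\le1$ the elements $s_{n,i}(f_n)$ are contractions with orthogonal ranges. Hence $\sum_n\operatorname{Tr}(\Delta_n)\int f_n^2\le1$. Let $f_n$ increase to the indicator function of $[0,c_n)$. By (9),
$$\sum_nc_n\operatorname{Tr}\Delta_n\le1=\sum_nc_nd_n.$$
So $\Delta_n=1$ for all $n$, and (12) says that $\phi$ is a trace. ∎

**Proposition 7.5.** Let $G$ act on an admissible algebra $A$, and let $B=A\otimes\mathcal Z_G$. If $A$ is stably finite, then $B$ is regular. If $A$ is a Kirchberg algebra, then so is $B^G$, and the action on $B$ is isometrically shift-absorbing.

*Proof.* Splitting off one factor $\mathcal T$, Lemma 7.2 shows that $B^G$ is simple. The factor $\mathcal Z$ with trivial action makes $B^G$ $\mathcal Z$-stable. Lemma 7.4 gives (R3). The action is faithful, since the $V_n$ separate the points of $G$.

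Suppose $z$ in the weak closure of $\mathcal Z_G$ commutes with $(\mathcal Z_G)^G$. For a tuple $(x_i)$ in $\mathcal Z_G$, the element $z$ commutes with $v_k$ from (11), and asymptotically commutes with $s_j^{(k)}$ in $\|\cdot\|_2$. So it asymptotically commutes with
$$v_ks_j^{(k)}=x_j\,(f(h)^2)^{(k)}.$$
Taking weak limits gives $[z,x_j]=0$, so $z$ is a scalar. By Lemma 7.1, $\mathcal Z_G$ satisfies (R1). Hence so does $B$ when $A$ is stably finite.

If $A$ is a Kirchberg algebra, then $B^G$ is admissible and has no traces, by (R3). So it is a Kirchberg algebra. For $z\in B\cap(B^G)'$ and a tuple $(x_i)$ in $B$, the argument above gives $\|[z,x_j](f(h)^2)^{(k)}\|\to0$. This norm also converges to $\|[z,x_j]\|\,\|f\|^2$. So the action is minimal, and (F4) applies. ∎

## 8. Proofs of the main theorems

**Proof of Theorem A.** The embedding $A\to A\otimes\mathcal Z_G$ induces an isomorphism of invariants, and likewise for $B$. This gives necessity. Sufficiency follows from Proposition 7.5, together with Theorem 6.3(b) in the stably finite case and (F4) in the purely infinite case. ∎

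**Proof of Theorem B(1).** Absorption implies regularity by Proposition 7.5.

Conversely, let $A$ be regular. Ignoring the actions, write $A=A_0\otimes\mathcal Z$, and let $\varphi_0:A\to A\otimes\mathcal Z_G$ be $\mathrm{id}_{A_0}$ tensored with an isomorphism $\mathcal Z\to\mathcal Z\otimes\mathcal Z_G$. It has the same KK-class and the same trace map as the first factor embedding. That embedding is a unital $KK^G$-equivalence, so Theorem 6.3(a) applies. The last assertion is Lemma 7.1. ∎

**Proof of Theorem B(2).** By (F6), $A^G$ is admissible. Choose $y_n\in A^G_+$ to be one of $n$ orthogonal, equivalent, nonzero positive elements. Apply the definition with $y=y_n$, growing finite sets and tolerance $1/n$, and average the resulting maps over $G$. We get an equivariant homomorphism $\rho:C(G)\to E_A\cap A'$ with $\rho(1)=(p_n)_n$. Here $p_n\ne0$, and $\sigma(1-p_n)\le1/n$ for all $\sigma\in T(A^G)$. The action is minimal by Lemma 2.2.

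Let $\sigma\in T(A^G)$, and let $\bar\sigma$ be an associated limit trace on $E_A^G$. With $\Phi$ as in (2), the formula $\tau(a)=\bar\sigma(\Phi(\hat a))$ defines a trace on $A$. For $a\in A^G$ it gives $\tau(a)=\lim_n\sigma(p_na)=\sigma(a)$. This proves (R3).

If $A$ is stably finite, then $q\rho$ is unital. So the action is regular, and part (1) applies. Otherwise $A^G$ has no traces, so it is a Kirchberg algebra, and the action is isometrically shift-absorbing by (F4). Then Proposition 7.5 and (F4) give $A\cong_GA\otimes\mathcal Z_G$. ∎

**Proof of Theorem B(3).** The two absorption properties are equivalent by Proposition 7.5 and (F4). In view of part (2), it remains to show that they imply the tracial Rokhlin property with comparison.

Give $\mathcal O_2$ and $\mathcal O_\infty$ trivial actions, and put $O=\mathcal O_\infty\otimes\mathcal Z_G$. By Proposition 7.5 and (F4),
$$A\cong_GA\otimes O^{\otimes\mathbb N},\qquad\mathcal O_2\otimes\mathcal Z_G\cong_G\mathcal O_2\otimes Y\otimes\mathcal Z_G.$$
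Since $C(G)\subset Y$ and $\mathcal O_2$ embeds nonunitally in $\mathcal O_\infty$, there is a nonzero equivariant homomorphism $C(G)\to O$.

Place it in a distant tensor factor of $A\otimes O^{\otimes\mathbb N}$, and let $p$ be the image of $1$. The map is approximately central, and $\|pxp\|$ is close to $\|x\|$. The three comparison conditions hold because $A$ and $A^G$ are purely infinite and simple. ∎

Corollary C follows from Theorems A and B.

**Further consequences.** Every action in Corollary C absorbs the trivial action on $\mathcal Z$, because $\mathcal Z_G$ does. By Theorem 6.3, $\mathcal Z_G$ is the unique regular action on $\mathcal Z$ whose unit map is a $KK^G$-equivalence. By Proposition 6.2, it is strongly self-absorbing. Finally, the invariant of an arbitrary action on a classifiable algebra is realized by exactly one $\mathcal Z_G$-absorbing action, up to conjugacy.

## References

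- [AHKT] H. Araki, R. Haag, D. Kastler, M. Takesaki, *Extension of KMS states and chemical potential*, Comm. Math. Phys. 53 (1977).
- [AK] Y. Arano, Y. Kubota, *Compact Lie group actions with continuous Rokhlin property*, arXiv:1512.06333.
- [BEK] O. Bratteli, G. Elliott, A. Kishimoto, *Quasi-product actions of a compact group on a C\*-algebra*, J. Funct. Anal. 115 (1993).
- [BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, AMS, 2008.
- [CETW] J. Castillejos, S. Evington, A. Tikuisis, S. White, *Classifying maps into uniform tracial sequence algebras*, arXiv:2006.04485.
- [CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I*, arXiv:2307.06480.
- [EK] G. Elliott, D. Kucerovsky, *An abstract Voiculescu–Brown–Douglas–Fillmore absorption theorem*, Pacific J. Math. 198 (2001).
- [Ga] J. Gabe, *A new proof of Kirchberg's $\mathcal O_2$-stable classification*, J. reine angew. Math. 761 (2020).
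- [Gar] E. Gardella, *Compact group actions with the Rokhlin property*, Trans. Amer. Math. Soc. 371 (2019).
- [GS] J. Gabe, G. Szabó, *The dynamical Kirchberg–Phillips theorem*, Acta Math. 232 (2024).
- [HaR] D. Handelman, W. Rossmann, *Actions of compact groups on AF C\*-algebras*, Illinois J. Math. 29 (1985).
- [HjR] J. Hjelmborg, M. Rørdam, *On stability of C\*-algebras*, J. Funct. Anal. 155 (1998).
- [I1] M. Izumi, *Finite group actions on C\*-algebras with the Rohlin property I*, Duke Math. J. 122 (2004).
- [I2] M. Izumi, *Minimal compact group actions on C\*-algebras with simple fixed point algebras*, arXiv:2405.03231.
- [Ka] G. Kasparov, *The operator K-functor and extensions of C\*-algebras*, Math. USSR Izv. 16 (1981).
- [KR] E. Kirchberg, M. Rørdam, *Central sequence C\*-algebras and tensorial absorption of the Jiang–Su algebra*, J. reine angew. Math. 695 (2014).
- [Ku] A. Kumjian, *On certain Cuntz–Pimsner algebras*, Pacific J. Math. 217 (2004).
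- [LN] M. Laca, S. Neshveyev, *KMS states of quasi-free dynamics on Pimsner algebras*, J. Funct. Anal. 211 (2004).
- [Me] R. Meyer, *On the classification of group actions on C\*-algebras up to equivariant KK-equivalence*, arXiv:1906.11163.
- [MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).
- [MP1] J. Mohammadkarimi, N. C. Phillips, *Compact group actions with the tracial Rokhlin property*, arXiv:2110.12135.
- [MP2] J. Mohammadkarimi, N. C. Phillips, *Compact group actions with the tracial Rokhlin property II: Examples and nonexistence theorems*, arXiv:2505.04661.
- [MT] T. Masuda, R. Tomatsu, *Classification of minimal actions of a compact Kac algebra with amenable dual*, Comm. Math. Phys. 274 (2007).
- [Mu] M. Mukohara, *Inclusions of simple C\*-algebras arising from compact group actions*, J. Funct. Anal. (2025).
- [P] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$*, Fields Inst. Commun. 12 (1997).
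- [R] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [Sch] C. Schafhauser, *KK-rigidity of simple nuclear C\*-algebras*, arXiv:2408.02745.
- [Sz] G. Szabó, *The uniqueness theorem for Kasparov theory*, arXiv:2601.23029.
- [X] *A classification theorem for amenable, strongly outer actions*, arXiv:2612.11494.
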